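\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}

\title[Growth of partial quotients in missing-digit sets]{Growth of partial quotients in missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the Hausdorff dimension of the classical sets defined by the growth of partial quotients inside Cantor sets defined by digits. There is an absolute constant $c>0$ with the following property. If $K$ is a missing-digit set of dimension greater than $1-c$, in any base, then the points of $K$ whose partial quotients tend to infinity form a set of dimension $\dim_HK-1/2$. So do the points of $K$ whose geodesic on the modular surface diverges on average. The points of $K$ whose first $n$ partial quotients have sum asymptotic to $\exp(n^\gamma)$ form a set of dimension $\dim_HK$ for $\gamma<1/2$, and $\dim_HK-1/2$ for $\gamma\ge1/2$. On the way we show that all these growth conditions are satisfied by measures of maximal dimension with polynomial Fourier decay. Level sets of Birkhoff averages are treated by the same method.
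\end{abstract}

\maketitle

\section{Introduction}

Let $x=[a_1(x),a_2(x),\dots]$ be the continued fraction expansion of an irrational $x\in(0,1)$, and let $p_n/q_n$ be its convergents. Write
\[
S_n(x)=\sum_{j=1}^na_j(x),\qquad T_n(x)=\max_{j\le n}a_j(x).
\]
The sums $S_n$ obey a weak law of large numbers (Khintchine \cite{Kh35}) but no strong law (Philipp \cite{Ph88}). Prescribed rates of growth are therefore studied through Hausdorff dimension, denoted by $\dim_H$. The first result is due to Good \cite{Go}, who proved that
\[
G=\{x:\ a_n(x)\to\infty\}
\]
has dimension $1/2$. The larger set
\[
\cD=\Big\{x:\ \frac{\log q_n(x)}n\to\infty\Big\}
\]
has the same dimension. It consists of the points whose geodesic ray on the modular surface diverges on average. For $\gamma,\alpha>0$, put
\[
E_\gamma=\Big\{x:\lim_{n\to\infty}\frac{S_n(x)}{\exp(n^\gamma)}=1\Big\},\quad
F(\gamma,\alpha)=\Big\{x:\lim_{n\to\infty}\frac{T_n(x)}{\exp(n^\gamma)}=\alpha\Big\}.
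\]
The dimension of $E_\gamma$ is $1$ for $\gamma<1/2$ (Wu and Xu \cite{WX11}) and $1/2$ for $\gamma\ge1$ (Xu \cite{Xu}). Liao and Rams \cite{LR} found that it jumps from $1$ to $1/2$ at $\gamma=1/2$. They proved the same for $F(\gamma,\alpha)$, where the value at $\gamma=1/2$ was supplied by Ma \cite{Ma}. Linear growth is treated in \cite{IJ}, and other rates in \cite{FMZ}.

Following Mahler \cite{Mah}, one asks what becomes of such theorems inside a Cantor set. Let $b\ge2$ and $D\subset\{0,\dots,b-1\}$. The \emph{missing-digit set} $K=K(b,D)$ consists of the numbers $d_0+\sum_{i\ge1}d_ib^{-i}$ with $d_0\in\mathbb Z$ and $d_i\in D$ for $i\ge1$. Its dimension is $\log\#D/\log b$. If continued fractions and base-$b$ expansions are independent, codimensions should add:
\begin{equation}\label{add}
\dim_H(E\cap K)=\dim_HE+\dim_HK-1.
\end{equation}

The behaviour of almost every point of $K$ is now well understood, through the work of Einsiedler, Fishman and Shapira \cite{EFS}, Simmons and Weiss \cite{SW}, Khalil and L\"uthi \cite{KL}, and B\'enard, He and Zhang \cite{BHZ}. Much less is known about dimension. For missing-digit sets in large bases, Yu \cite{Yu} and Chow, Varj\'u and Yu \cite{CVY} obtained \eqref{add} for sets of well approximable numbers with exponent close to the critical one. Those are limsup sets, whereas $G$, $\cD$ and $E_\gamma$ impose a condition at all large scales. The problem for divergent geodesics is the one-dimensional form of a question of Bugeaud, Cheung and Chevallier \cite{BCC} about singular vectors on fractals. Khalil \cite{Kha} proved an upper bound for self-similar sets, which in our situation reads
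\begin{equation}\label{khalil}
\dim_H(\cD\cap K)\le\tfrac12\dim_HK.
\end{equation}
To our knowledge, the exact value has not been found for any Cantor set $K(b,D)$ of dimension above $1/2$, and it was not known whether such a set meets $G$.

We prove \eqref{add} for all missing-digit sets of large enough dimension.

\begin{thm}\label{good}
There is an absolute constant $c>0$ such that every missing-digit set $K$ with $\dim_HK>1-c$ satisfies
\[
\dim_H(G\cap K)=\dim_H(\cD\cap K)=\dim_HK-\frac12.
\]
\end{thm}

Thus \eqref{khalil} is not sharp. The jump found by Liao and Rams survives in $K$, at the same place and with the same height.

\begin{thm}\label{jump}
For $K$ as in Theorem \ref{good} and all $\gamma,\alpha>0$,
\[
\dim_H(E_\gamma\cap K)=\dim_H(F(\gamma,\alpha)\cap K)=
\begin{cases}\dim_HK&\text{if }\gamma<1/2,\\ \dim_HK-\frac12&\text{if }\gamma\ge1/2.\end{cases}
\]
\end{thm}

The only assumption on $b$ and $D$ is the bound on the dimension. Both theorems hold for every translate $K+\omega$, $\omega\in\R$, and we prove them in this form. Since $-K$ is again a missing-digit set, it follows that $G+K=\R$. The constant $c$ comes from the sum-product theorem and is small. Our proof does not reach the middle-third Cantor set, for which \eqref{add} predicts the value $\log2/\log3-1/2$. Nor does it cover doubly exponential growth of $S_n$.

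\medskip
The first step of the proof gives the following. We write $e(t)=e^{2\pi it}$ and $\widehat\nu(\xi)=\int e(-\xi x)\,d\nu(x)$.

\begin{thm}\label{fourier}
There is an absolute constant $\eta>0$ such that each of the sets $G$, $E_\gamma$, $F(\gamma,\alpha)$ carries a probability measure $\nu$, of the same Hausdorff dimension as the set, with $\widehat\nu(\xi)=O(|\xi|^{-\eta})$.
\end{thm}

By \cite{DEL}, the numbers normal in every base therefore have full dimension in each of these sets. Fourier decay on sets of continued fractions goes back to Kaufman \cite{Ka}. His method and its developments \cite{QR,JS,FW} need dimension greater than $1/2$, which is just what fails here. Bourgain and Dyatlov \cite{BD} removed this restriction for Schottky groups by means of the sum-product theorem, and Sahlsten and Stevens \cite{SS} did so for Gibbs measures of nonlinear expanding maps. Lemma \ref{decay} below follows the scheme of \cite{BD}. We need it for non-stationary measures with unbounded partial quotients, with uniform constants, and for two points at once.

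The idea of combining a Fourier estimate with the largeness of $K$ comes from Yu \cite{Yu}, who assumes that the Fourier transform of the natural measure on $K$ has small $\ell^1$ norm. We replace that assumption by a variance estimate, Lemma \ref{digit}. It says that the $(m+1)$-th base-$b$ digit of a random continued fraction is independent of the first $m$ digits, up to an exponentially small additive error. When $\dim_HK$ is close to $1$, this error is smaller than the probability that the first $m$ digits lie in $D$. Both bounds in \eqref{add} follow from this.

\section{Preliminaries}

For a word $w=(a_1,\dots,a_n)$ of positive integers, put $|w|=n$ and
\[
q(w)=q_n,\qquad x(w)=\frac{p_n}{q_n},\qquad y(w)=\frac{q_{n-1}}{q_n},
\]
\[
j_w(x)=q_n+q_{n-1}x,\qquad f_w(x)=\frac{p_n+p_{n-1}x}{j_w(x)},\qquad I(w)=f_w([0,1]).
\]
For the empty word, $q=1$ and $f$ is the identity. We use the standard relations
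\begin{equation}\label{basic}
q(u)q(v)\le q(uv)\le2q(u)q(v),\qquad \tfrac12q(w)^{-2}\le|I(w)|\le q(w)^{-2},
\end{equation}
\begin{equation}\label{cocycle}
f_w(x)-f_w(x')=\frac{(-1)^{|w|}(x-x')}{j_w(x)j_w(x')},\qquad j_{uv}(x)=j_u(f_v(x))\,j_v(x).
\end{equation}
Also $q(w)\ge2^{(|w|-1)/2}$, and the distortion of $f_w$ on $[0,1]$ is at most $4$. Reversing a word preserves $q$ and exchanges $x(w)$ and $y(w)$. A rational number equals $x(w)$ for at most two words.

Fix $\sigma\in(0,1/2]$. For the theorems of the introduction, $\sigma=1/2$. In this section constants depend only on $\sigma$, unless indicated otherwise.

A \emph{block} of size $\Lambda\ge2$ is a nonempty set of words $w$ with $\Lambda\le q(w)\le2\Lambda$, whose lengths all have the same parity. A \emph{system} is a sequence $\cB=(B_n)_{n\ge1}$ of blocks, of sizes $\Lambda_n$. Choose $w_n\in B_n$ uniformly and independently, and put
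\[
W_{i,j}=w_{i+1}\cdots w_j,\qquad \Lambda_{i,j}=\prod_{i<l\le j}\Lambda_l,\qquad N_{i,j}=\prod_{i<l\le j}\#B_l.
\]
Then $\Lambda_{i,j}\le q(W_{i,j})\le4^{j-i}\Lambda_{i,j}$. Let $\nu$ be the law of $[w_1w_2\cdots]$, and let $\nu_u$ be its image under $f_u$. The shifted system $(B_{n+1},B_{n+2},\dots)$ is denoted by $\cB^{(n)}$, and its measure by $\nu^{(n)}$. Thus $\nu_u=\E\,\nu^{(n)}_{uW_{0,n}}$.

For $R>1$, let $n(R)$ be the least $n$ with $\Lambda_{0,n}\ge R$. We call $\cB$ \emph{$(\epsilon,R)$-good} if $n(R)\le\epsilon\log R$ and
\[
\Lambda_j\le R^\epsilon,\qquad N_{i,j}\ge R^{-\epsilon}\Lambda_{i,j}^{2\sigma}\qquad\text{for }0\le i<j\le n(R).
\]
In that case,
\begin{equation}\label{shift}
\cB^{(i)}\text{ is }(\epsilon/\beta,R')\text{-good whenever }R^\beta\le R'\le R/\Lambda_{0,i}.
\end{equation}

\begin{lem}\label{frost}
Let $\cB$ be $(\epsilon,R)$-good, with $R^\epsilon\ge8$. Let $0\le i<j\le n(R)$, and let $J$ be an interval of length $r\in[\Lambda_{i,j}^{-2},1]$. Then each of the events $I(W_{i,j})\cap J\neq\emptyset$ and $y(W_{i,j})\in J$ has probability at most $R^{9\epsilon}r^\sigma$.
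\end{lem}

\begin{proof}
Let $l>i$ be least with $\Lambda_{i,l}^2\ge1/r$. Then $1/r\le q(W_{i,l})^2\le R^{5\epsilon}/r$. If $I(W_{i,j})$ meets $J$, then $x(W_{i,l})$ is within $r$ of $J$. Distinct rationals with denominators at most $Q$ are $Q^{-2}$ apart, so there are at most $8R^{5\epsilon}$ possible words $W_{i,l}$.

A word has at most three prefixes with $q$ in a given interval $[\Lambda,2\Lambda]$. Hence it comes from at most $3^{l-i}\le R^{2\epsilon}$ sequences $(w_{i+1},\dots,w_l)$. Each sequence has probability $N_{i,l}^{-1}\le R^\epsilon r^\sigma$. This proves the first bound, and the second follows by reversing the words.
\end{proof}

We use Bourgain's sum-product estimate \cite{Bo} in the following form.

\begin{lem}[{\cite[Proposition 3.2]{BD}}]\label{sumprod}
For every $\kappa>0$ there are $k\in\N$, $\tau\in(0,1)$ and $C>0$ with the following property. Let $\theta\in\R$, $|\theta|\ge1$. Let $\mu_1,\dots,\mu_k$ be measures on $[1/4,1]$ of mass at most $1$, such that
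\[
(\mu_i\times\mu_i)\{(t,t'):|t-t'|\le\rho\}\le\rho^\kappa\qquad\text{for }|\theta|^{-1}\le\rho\le|\theta|^{-\tau}.
\]
Then $\big|\int e(\theta t_1\cdots t_k)\,d\mu_1(t_1)\cdots d\mu_k(t_k)\big|\le C|\theta|^{-\tau}$.
\end{lem}

\begin{lem}\label{decay}
There are $\epsilon_1,\eta\in(0,1)$ and $R_1$ such that the following holds. Let $R\ge R_1$, let $\cB$ be $(\epsilon_1,R)$-good, and let $W=W_{0,n}$ with $\Lambda_{0,n}^2\ge R^{1-\epsilon_1}$. Let $u$ be any word, possibly empty, and suppose that
\[
R^{1-\epsilon_1}\le\frac{|\xi+\xi'|}{q(u)^2}\le R^{1+\epsilon_1},\qquad \frac{|\xi'|}{q(u)^2}\le R^{1+\epsilon_1}.
\]
Then for all $x,x'\in[0,1]$,
\begin{equation}\label{twopoint}
\big|\E\,e\big(\xi f_{uW}(x)+\xi'f_{uW}(x')\big)\big|\le R^{-\eta}.
\end{equation}
In particular, $|\widehat{\nu_u}(\xi)|\le R^{-\eta}$ when $R^{1-\epsilon_1}\le|\xi|q(u)^{-2}\le R^{1+\epsilon_1}$.
\end{lem}

\begin{proof}
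The last assertion follows from \eqref{twopoint} by taking $\xi'=0$ and integrating in $x$. Conditioning on the later blocks, we may assume $n\le n(R)$.

Take $k$ and $\tau$ from Lemma \ref{sumprod} with $\kappa=\sigma/5$, and define $Q$ by $R=Q^{4k+3}$. We write $X\lesssim Y$ if $X\le R^{C\epsilon_1}Y$, where $C$ does not depend on $\epsilon_1$. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Throughout, $\epsilon_1$ is small in terms of $\sigma,k,\tau$, and $R$ is large.

\smallskip
\emph{Step 1: doubling.} Group consecutive blocks so that
\[
W=A_0V_1A_1\cdots V_kA_kY,
\]
where each $A_i$ and each $V_i$ is a word $W_{l,l'}$ with $Q\le\Lambda_{l,l'}\le QR^{\epsilon_1}$. These words are independent, and $q(A_i)\approx q(V_i)\approx Q$. The sizes of the blocks which make up $Y$ have product $\gtrsim Q^{1/2}$.

Put $U=uA_0V_1\cdots V_kA_k$. Let $\tilde Y$ be an independent copy of $Y$, and put
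\[
z=f_Y(x),\quad z'=f_Y(x'),\quad \tilde z=f_{\tilde Y}(x),\quad \tilde z'=f_{\tilde Y}(x').
\]
Then $|z-z'|+|\tilde z-\tilde z'|\lesssim Q^{-1}$. By the Cauchy--Schwarz inequality in $U$, the square of the left side of \eqref{twopoint} is at most $\E\,e(\Phi)$, where
\[
\Phi=\xi\big(f_U(z)-f_U(\tilde z)\big)+\xi'\big(f_U(z')-f_U(\tilde z')\big).
\]
By Lemma \ref{frost}, outside an event of probability $\lesssim Q^{-\sigma/2}$ we have
\begin{equation}\label{apart}
|z-\tilde z|\ge Q^{-1/2}.
\end{equation}

\smallskip
\emph{Step 2: the phase is a product.} Put $x_i=x(A_i)$, $y_i=y(A_{i-1})$ and
\[
Z_i=j_{V_i}(x_i)\big(1+y_if_{V_i}(x_i)\big)\approx Q\qquad(1\le i\le k).
\]
The logarithm of $Z_i$ is $1$-Lipschitz in each of $x_i$ and $y_i$. Moreover $|I(A_i)|\le Q^{-2}$ and $|y(uA_0)-y_1|\le Q^{-2}$. Repeated use of \eqref{cocycle} therefore gives, for $t\in[0,1]$,
\[
j_U(t)=\Delta\,Z_1\cdots Z_k\,j_{A_k}(t)\big(1+O(Q^{-2})\big),\quad \Delta=q(uA_0)q(A_1)\cdots q(A_{k-1}).
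\]
Both terms of $\Phi$ are $\lesssim Q$ in absolute value. By \eqref{cocycle} again,
\[
\big|\Phi-\Theta(Z_1\cdots Z_k)^{-2}\big|\lesssim Q^{-1},
\]
where
\[
\Theta=\pm\Delta^{-2}\Big(\xi\big(f_{A_k}(z)-f_{A_k}(\tilde z)\big)+\xi'\big(f_{A_k}(z')-f_{A_k}(\tilde z')\big)\Big).
\]
The sign is fixed by the parities of the blocks, so $\Theta$ does not depend on $V_1,\dots,V_k$. Replacing $z',\tilde z'$ by $z,\tilde z$ changes $\Theta$ by an amount $\lesssim Q^{2k}$. After this replacement its absolute value is $\approx Q^{2k+1}|z-\tilde z|$. So \eqref{apart} implies
\begin{equation}\label{theta}
Q^{1/2}\lesssim|\Theta|Q^{-2k}\lesssim Q.
\end{equation}

\smallskip
\emph{Step 3: non-concentration.} Let $V_i'$ be an independent copy of $V_i$, and let $Z_i'$ be the corresponding value of $Z_i$. Denote the convergents of $V_i$ by $p_\ell/q_\ell$, where $\ell=|V_i|$. Then $Z_i=q_\ell+q_{\ell-1}x_i+(p_\ell+p_{\ell-1}x_i)y_i$. Hence
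\[
Z_i-Z_i'=(c_0+c_1x_i)+(c_2+c_3x_i)y_i,
\]
where the coefficients depend only on $V_i,V_i'$. The coefficient $c_0$ is the difference of the denominators of $x(V_i)$ and $x(V_i')$, and $c_2$ is the difference of their numerators.

Let $Q^{-2}\le\rho\le1$ and $r=\rho^{1/3}$. If $|c_0|,|c_2|\le rQ$, then $|x(V_i)-x(V_i')|\le2r$. By Lemma \ref{frost} this has probability $\lesssim r^\sigma$. Next, if $\max(|a|,|a'|)\ge H$, the set of $t\in[0,1]$ with $|a+a't|\le rH$ is an interval of length $O(r)$. Apply this together with Lemma \ref{frost}, first to $x_i$ and then to the independent variable $y_i$. Outside an event of probability $\lesssim r^\sigma$, we get first
\[
\max(|c_0+c_1x_i|,|c_2+c_3x_i|)>r^2Q,
\]
and then $|Z_i-Z_i'|>r^3Q$. Thus $\Prob(|Z_i-Z_i'|\le\rho Q)\lesssim\rho^{\sigma/3}$.

Now apply Markov's inequality for each dyadic $\rho$. Outside a set of $(A_0,\dots,A_k)$ of probability $\lesssim Q^{-\sigma\tau/48}$, we have for all $i$
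\begin{equation}\label{noncon}
\Prob\big(|Z_i-Z_i'|\le\rho Q\ \big|\ A_0,\dots,A_k\big)\le2\rho^{\sigma/4}\qquad(Q^{-2}\le\rho\le Q^{-\tau/4}).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Fix $A_0,\dots,A_k,Y,\tilde Y$ satisfying \eqref{apart} and \eqref{noncon}. The variables $Z_i$ are then independent. Split their ranges into $O(\log R)$ intervals $[\bar Z_i,2\bar Z_i)$, with $\bar Z_i\approx Q$. For one choice of these intervals, let $\mu_i$ be the law of $(\bar Z_i/Z_i)^2$ restricted to the event $Z_i\in[\bar Z_i,2\bar Z_i)$. Put $\theta=\Theta(\bar Z_1\cdots\bar Z_k)^{-2}$.

By \eqref{theta}, $Q^{1/3}\le|\theta|\le Q^{3/2}$. For $Q^{-3/2}\le\rho\le Q^{-\tau/3}$, \eqref{noncon} gives
\[
(\mu_i\times\mu_i)\{|t-t'|\le\rho\}\le2(4\rho\bar Z_i/Q)^{\sigma/4}\le\rho^{\sigma/5}.
\]
So Lemma \ref{sumprod} applies, and the conditional expectation of $e(\Theta(Z_1\cdots Z_k)^{-2})$ is $\lesssim Q^{-\tau/3}$ in absolute value. Collecting the errors, $\E\,e(\Phi)\lesssim Q^{-\sigma\tau/48}$. This gives \eqref{twopoint} with $\eta=\sigma\tau/(100(4k+3))$.
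\end{proof}

Let now $K=K(b,D)$ and $\delta=\dim_HK$, so that $\#D/b=b^{\delta-1}$. Let $K_m$ be the $1$-periodic set of numbers whose first $m$ digits after the point lie in $D$. It is a union of intervals $[ib^{-m},(i+1)b^{-m})$, and $K=\bigcap_m\overline{K_m}$.

\begin{lem}\label{digit}
There are $\epsilon_2,\eta_2\in(0,1)$, and for each $b$ a number $R_2(b)$, such that the following holds. Let $u$ be a word and $m\in\N$. Suppose that $R=b^m/q(u)^2\ge R_2(b)$ and that $\cB$ is $(\epsilon_2,R)$-good. Then for every $D$ and every $\omega\in\R$,
\[
\big|\nu_u(K_{m+1}+\omega)-b^{\delta-1}\nu_u(K_m+\omega)\big|\le R^{-\eta_2}.
\]
\end{lem}

\begin{proof}
Put $\beta=\min(\epsilon_1,\eta)/4$ and $\epsilon_2=\epsilon_1\beta/300$. Let $\zeta=b^h$ be the largest power of $b$ not exceeding $R^\beta$. For large $R$ we have $\zeta\ge R^{\beta/2}$ and $\zeta\ge b^2$. Put $X(x)=b^{m-h}(x-\omega)$ and
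\[
H=\one_{K_{h+1}}-b^{\delta-1}\one_{K_h}.
\]
The quantity to be estimated is
\[
\Sigma=\int\one_{K_{m-h}}(x-\omega)\,H(X(x))\,d\nu_u(x).
\]
The function $H$ is $1$-periodic and bounded by $1$. It has jumps only at multiples of $1/(b\zeta)$, and it has mean zero on each interval $[i/\zeta,(i+1)/\zeta)$.

\smallskip
\emph{Step 1: smoothing.} Lemma \ref{decay} gives $|\int e(jX)\,d\nu_u|\le R^{-\eta}\le\zeta^{-4}$ for $1\le j\le\zeta^3$. By the Erd\H os--Tur\'an inequality, the law of $X\bmod1$ under $\nu_u$ has discrepancy $O(\zeta^{-3})$.

Let $\tilde H(t)=\sum_{|j|\le\zeta^3}h_je(jt)$ be the Fej\'er mean of $H$ of order $\zeta^3$. Then $|H-\tilde H|=O(\zeta^{-1})$ at distance at least $\zeta^{-2}$ from the jumps. So replacing $H$ by $\tilde H$ changes $\Sigma$ by $O(b/\zeta)=O(\zeta^{-1/2})$. We have $\sum|h_j|^2\le1$. Also, $H$ has a periodic primitive bounded by $1/\zeta$, so Parseval's identity gives
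\begin{equation}\label{low}
\sum_{|j|\le\zeta^{3/4}}|h_j|^2=O(\zeta^{-1/2}).
\end{equation}

\smallskip
\emph{Step 2: removing the early digits.} Let $n$ be least with $\Lambda_{0,n}^2\ge R\zeta^{-1/2}$, and let $W=W_{0,n}$. For large $R$,
\begin{equation}\label{size}
b^{m-h}\zeta^{1/2}\le q(uW)^2\le b^{m-h}\zeta^{1/2+1/20}.
\end{equation}
So $X(I(uW))$ has length at most $\zeta^{-1/2}$. By the discrepancy bound, it contains an integer with probability $O(\zeta^{-1/2})$. If it does not, then $\one_{K_{m-h}}(x-\omega)$ is constant on $I(uW)$. Writing $\phi_W(j)=\int e(jX)\,d\nu^{(n)}_{uW}$, we obtain
\[
|\Sigma|\le\E\Big|\sum_jh_j\phi_W(j)\Big|+O(\zeta^{-1/2}).
\]

\smallskip
\emph{Step 3: the variance.} We expand $\E|\sum_jh_j\phi_W(j)|^2$. For $j\ne j'$, apply \eqref{twopoint} with $\xi=jb^{m-h}$ and $\xi'=-j'b^{m-h}$, and integrate in $x,x'$ against $\nu^{(n)}$. This gives
\[
\big|\E\,\phi_W(j)\overline{\phi_W(j')}\big|\le R^{-\eta}\le\zeta^{-4}.
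\]
So the off-diagonal terms contribute $O(\zeta^{-1})$.

The diagonal terms with $|j|\le\zeta^{3/4}$ are bounded by \eqref{low}. For $\zeta^{3/4}<|j|\le\zeta^3$, the number $R'=|j|b^{m-h}/q(uW)^2$ lies in $[\zeta^{1/5},\zeta^3]$, by \eqref{size}. By \eqref{shift}, $\cB^{(n)}$ is $(\epsilon_1,R')$-good. Lemma \ref{decay}, with the prefix $uW$, gives $|\phi_W(j)|\le\zeta^{-\eta/5}$.

Altogether $\Sigma=O(\zeta^{-\eta/5})$, and we may take $\eta_2=\beta\eta/20$.
\end{proof}

\begin{lem}\label{mass}
Suppose that $1-\delta\le\eta_2/2$, and that $\cB$ is $(\epsilon_2,R)$-good for all $R\ge R_*$, where $R_*\ge R_2(b)$. Put
\[
M_m=b^{m(1-\delta)}\nu_u(K_m+\omega).
\]
If $m\ge m_0$ and $b^{m_0}\ge R_*q(u)^2$, then
\begin{equation}\label{cauchy}
|M_m-M_{m_0}|\le C_b\,q(u)^{2(1-\delta)}R_*^{-\eta_2/2}.
\end{equation}
Moreover, for all $m$,
\begin{equation}\label{bounded}
M_m\le C_b\big(R_*q(u)^2\big)^{1-\delta}.
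\end{equation}
\end{lem}

\begin{proof}
With $R=b^m/q(u)^2\ge R_*$, Lemma \ref{digit} gives
\[
|M_{m+1}-M_m|\le b\,q(u)^{2(1-\delta)}R^{1-\delta-\eta_2}.
\]
Summing a geometric series gives \eqref{cauchy}. For \eqref{bounded}, take the least admissible $m_0$, and use $M_m\le b^{m(1-\delta)}$ for $m\le m_0$.
\end{proof}

\section{Proofs}

Set
\[
c(\sigma)=\min(\eta_2/2,\ \sigma\epsilon_2/24).
\]
In this section $K$ is a missing-digit set of dimension $\delta>1-c(\sigma)$, and $\omega\in\R$. The case $K=\R$ is allowed. We first prove a general lower bound and a general upper bound.

A system is \emph{regular of dimension $s$} if all words of $B_n$ have the same length $\ell_n$, and
\begin{equation}\label{regular}
\frac n{\log\Lambda_{0,n}}\to0,\qquad \frac{\log\Lambda_{n+1}}{\log\Lambda_{0,n}}\to0,\qquad \frac{\log N_{0,n}}{2\log\Lambda_{0,n}}\to s.
\end{equation}
Let $E(\cB)$ be the set of $x$ such that, for all large $n$, the partial quotients of $x$ in positions $\ell_1+\dots+\ell_{n-1}+1,\dots,\ell_1+\dots+\ell_n$ form a word of $B_n$.

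Let $\cB$ be regular of dimension $s\ge\sigma$, and let $\epsilon,\theta>0$. Then
\begin{equation}\label{reggood}
\cB^{(n)}\text{ is }(\epsilon,R)\text{-good for all large }R\text{ and all }n\text{ with }\Lambda_{0,n}^\theta\le R.
\end{equation}
Indeed, let $n'$ be least with $\Lambda_{n,n'}\ge R$. By \eqref{regular}, $\log\Lambda_{0,n'}=O(\log R)$. So the quantities $n'$, $\log\Lambda_j$ and $\log N_{i,j}-2s\log\Lambda_{i,j}$ are $o(\log R)$, uniformly for $i<j\le n'$.

\begin{prop}\label{lower}
If $\cB$ is regular of dimension $s\ge\sigma$, then
\[
\dim_H\big(E(\cB)\cap(K+\omega)\big)\ge s+\delta-1.
\]
\end{prop}

\begin{proof}
We first change the beginning of $\cB$, so that its measure is well placed with respect to $K+\omega$. Let $m_0$ be large, and put
\[
R_*=b^{m_0},\qquad \theta=\epsilon_2/4,\qquad P=R_*^\theta,\qquad h=\lceil1/\theta\rceil.
\]

\smallskip
\emph{Step 1: the first blocks.} Cut the expansion of an irrational $x$ into consecutive words $v_1,\dots,v_h$, each being the shortest one with $q(v_i)\ge P$. They have length $O(\log P)$. The \emph{class} of a word $v$ is the set of words of the same length whose $q$ lies in the same interval $[2^k,2^{k+1})$. It is a block of size $2^k$.

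Call $v_i$ \emph{poor} if $q(v_i)>P^2$, or if its class has fewer than $2^k$ elements. In the first case $v_i$ ends with a partial quotient larger than $P/2$. Otherwise it lies in one of $O(\log^2P)$ classes, and the intervals of a class with fewer than $2^k$ elements have total length at most $2/P$. By bounded distortion, the set of $x$ with a poor $v_i$ has Lebesgue measure $O(P^{-1}\log^2P)$.

The set $K_{m_0}+\omega$ has measure $R_*^{\delta-1}\ge P^{-1/2}$ in $(0,1)$, and $|I(v_1\cdots v_h)|\le R_*^{-2}$. Hence, for $x$ in a set of measure at least $R_*^{\delta-1}/2$, no $v_i$ is poor and $I(v_1\cdots v_h)\subset K_{m_0}+\omega$. Some sequence of classes $B_1',\dots,B_h'$ accounts for a proportion $\gg(\log R_*)^{-2h}$ of this set.

The intervals $I(w_1\cdots w_h)$, $w_i\in B_i'$, have disjoint interiors and comparable lengths. So a proportion $\gg R_*^{\delta-1}(\log R_*)^{-2h}$ of them lie in $K_{m_0}+\omega$. Thus for any system beginning with $B_1',\dots,B_h'$, and with $u$ empty,
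\begin{equation}\label{start}
M_{m_0}\gg(\log R_*)^{-2h}.
\end{equation}

\smallskip
\emph{Step 2: joining them to $\cB$.} For $n>h$, let $B_n'$ consist of the one-letter words $a$ with $\Lambda_n'\le a\le2\Lambda_n'$, where $\Lambda_n'=\lceil(\Lambda_{0,n-1}')^\theta\rceil$. All the blocks constructed so far satisfy $\#B_n'\ge\Lambda_n'\ge P/4$. They form a system which is $(\epsilon_2/2,R)$-good for every $R\ge R_*$, if $m_0$ is large.

Stop when the total length of the words reaches $\ell_1+\dots+\ell_N$, and continue with $B_{N+1},B_{N+2},\dots$. Let $\Lambda'$ be the product of the sizes before this switch. Then $\log\Lambda'$ grows at least exponentially in $N$, whereas $\log\Lambda_{0,N}=e^{o(N)}$ by \eqref{regular}. So $\Lambda'\ge\Lambda_{0,N}$ for large $N$. By \eqref{reggood}, $\cB^{(N)}$ is then $(\epsilon_2/2,R)$-good for all $R\ge\Lambda'$.

Hence the joined system is $(\epsilon_2,R)$-good for all $R\ge R_*$. It is regular of dimension $s$, and its measure is supported on a compact subset of $E(\cB)$. From now on, the notation $\nu$, $\Lambda_{i,j}$, $N_{i,j}$ refers to the joined system.

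\smallskip
\emph{Step 3: a measure on the intersection.} Let $\rho_m$ be the restriction of $b^{m(1-\delta)}\nu$ to $K_m+\omega$. By \eqref{start} and Lemma \ref{mass}, the masses of the $\rho_m$ are bounded above and away from zero, if $m_0$ was chosen large enough. Let $\rho$ be a weak limit point. It is a nonzero measure supported on $E(\cB)\cap(K+\omega)$.

Fix $\kappa>0$. Let $J$ be an open interval of small length $r$, and let $n$ be least with $\Lambda_{0,n}^2\ge1/r$. By \eqref{regular}, $N_{0,n}=r^{-s+o(1)}$, and every value $u$ of $W_{0,n}$ has $q(u)^2=r^{-1+o(1)}$. Therefore only $r^{-o(1)}$ of the intervals $I(u)$ meet $J$. By \eqref{reggood}, $\nu^{(n)}$ comes from a system which is $(\epsilon_2,R)$-good for all $R\ge r^{-\kappa}$. So \eqref{bounded} gives
\[
b^{m(1-\delta)}\nu^{(n)}_u(K_m+\omega)\le r^{-(1-\delta)(1+\kappa)+o(1)}
\]
for all $m$. It follows that $\rho(J)\le r^{s+\delta-1-\kappa+o(1)}$. The mass distribution principle finishes the proof.
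\end{proof}

For a set $\cW$ of words, let $X(\cW)$ be the set of $x$ with the following property: for every $\theta>0$ and all large $j$, each word $w=(a_{i+1}(x),\dots,a_j(x))$ with $0\le i<j$ and $q(w)\ge q_j(x)^\theta$ belongs to $\cW$.

\begin{prop}\label{upper}
Let $s\ge\sigma$, and suppose that $\#\{w\in\cW:q(w)\le Q\}=O(Q^{2s})$. Then
\[
\dim_H\big(X(\cW)\cap(K+\omega)\big)\le s+\delta-1.
\]
\end{prop}

\begin{proof}
Put $\epsilon=\epsilon_2/8$. Suppose that $x\in X(\cW)$ and $a_{j+1}\ge q_j^\epsilon$ infinitely often. Then $|x-x(w)|\le q(w)^{-2-\epsilon}$ for infinitely many $w\in\cW$. Such points form a set of dimension at most
\[
\frac{2s}{2+\epsilon}\le s-\frac{\sigma\epsilon}3\le s+\delta-1.
\]

Now suppose that $x\in X(\cW)$ and $a_{j+1}<q_j^\epsilon$ for all large $j$. Take a long prefix $u$ of its expansion, and cut the rest into words $w_1,w_2,\dots$ as follows. With $U_n=uw_1\cdots w_{n-1}$, let $w_n$ be the shortest word for which $q(w_n)\ge q(U_n)^\epsilon$. If $u$ is long enough, then for all $n$,
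\begin{equation}\label{cut}
w_n\in\cW,\qquad 4\le q(U_n)^\epsilon\le q(w_n)\le q(U_n)^{4\epsilon}.
\end{equation}
There are countably many $u$. So it suffices to fix $u$ and to consider the set $X_u$ of points $[uw_1w_2\cdots]$ satisfying \eqref{cut}.

To such a point we attach a system. Let $\Lambda_n$ be the largest power of $2$ not exceeding $q(w_n)$. Let $B_n$ consist of all words of $\cW$ with $q\in[\Lambda_n,2\Lambda_n]$ and with length of the same parity as $|w_n|$. Add to it the words $(a)$ or $(1,a-1)$, according to this parity, for $\Lambda_n\le a\le\Lambda_n+\Lambda_n^{2\sigma}$. Then
\[
w_n\in B_n,\qquad \Lambda_n^{2\sigma}\le\#B_n\le C\Lambda_n^{2s}.
\]
The block $B_n$ is determined by $\Lambda_n$ and the parity.

By \eqref{cut}, $\log\Lambda_n\gg(1+\epsilon)^n$, so $n(R)=O(\log\log R)$. For large $R$ and $n\le n(R)$ we thus have $q(U_n)\le R^2$, and hence $\Lambda_n\le R^{8\epsilon}$. Therefore all these systems are $(\epsilon_2,R)$-good for $R\ge R_*$, where $R_*$ depends only on $u$, $b$ and $\sigma$.

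Fix one of the systems and $n\ge1$. Choose $m$ with $b^{-m-1}<\Lambda_{0,n}^{-2}\le b^{-m}$. If $I(uW_{0,n})$ meets $K+\omega$, then it lies in the union of the sets $K_m+\omega+ib^{-m}$, $|i|\le2$. By \eqref{bounded}, this has probability $O(\Lambda_{0,n}^{-2(1-\delta)})$, uniformly in the system. So at most
\[
O\big(N_{0,n}\Lambda_{0,n}^{-2(1-\delta)}\big)=O\big(C^n\Lambda_{0,n}^{2(s+\delta-1)}\big)
\]
of the intervals $I(uW_{0,n})$ meet $K+\omega$. Each has length at most $\Lambda_{0,n}^{-2}$.

Taking all the possible sequences $(B_1,\dots,B_n)$, we get a cover of $X_u\cap(K+\omega)$. For $\kappa>0$, the sum of the $(s+\delta-1+\kappa)$-th powers of the lengths in this cover is
\[
\ll\prod_{i=1}^n\Big(2C\sum_{k\ge k_i}2^{-2\kappa k}\Big),
\]
where $k_i\gg(1+\epsilon)^i$ is a lower bound for $\log_2\Lambda_i$. This tends to $0$ as $n\to\infty$.
\end{proof}

For the rest of this section, $\sigma=1/2$, $c=c(1/2)$ and $\varphi(n)=\exp(n^\gamma)$.

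\begin{proof}[Proof of Theorem \ref{good}]
For $\kappa>0$, let $\cW_\kappa=\{w:|w|\le\kappa\log q(w)\}$. It is immediate that $G\subset\cD\subset X(\cW_\kappa)$. Let $t>0$ and $Z=\sum_{a\ge1}a^{-1-t}$. Since $q(w)$ is at least the product of the letters of $w$,
\begin{equation}\label{sparse}
\#\{w\in\cW_\kappa:q(w)\le Q\}\le Q^{1+t}\sum_{\ell\le\kappa\log Q}Z^\ell=O(Q^{1+2t})
\end{equation}
when $\kappa\log Z\le t$. Proposition \ref{upper} gives $\dim_H(\cD\cap(K+\omega))\le\delta-1/2$.

For the lower bound, let $B_n$ consist of the one-letter words $a$ with $2^n\le a\le2^{n+1}$. This system is regular of dimension $1/2$, and $E(\cB)\subset G$. Apply Proposition \ref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jump}]
Consider first $\gamma\ge1/2$. We claim that $E_\gamma$ and $F(\gamma,\alpha)$ are contained in $\cD$. For $\gamma\ge1$ they are contained in $G$. For $1/2\le\gamma<1$ we look along a subsequence, as in \cite{LR}. Let $\kappa>0$ and $n_k=\lceil(\kappa k)^{1/\gamma}\rceil$, so that $\varphi(n_k)\sim e^{\kappa k}$. If $x$ is in either set and $k$ is large, then $a_j(x)\ge e^{\kappa k-O(\log k)}$ for some $j\in(n_{k-1},n_k]$. Hence
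\[
\log q_{n_k}\ge(1+o(1))\frac{\kappa k^2}2=(1+o(1))\frac{n_k^{2\gamma}}{2\kappa}.
\]
As $n_{k+1}\sim n_k$ and $\kappa$ is arbitrary, $x\in\cD$. The upper bound now follows from Theorem \ref{good}.

For the lower bound we use the digit ranges of \cite{LR}. Put $\Lambda_n=\varphi(n)-\varphi(n-1)$ in the case of $E_\gamma$, and $\Lambda_n=\alpha\varphi(n)$ in the case of $F(\gamma,\alpha)$. For large $n$, let $B_n$ consist of the one-letter words $a$ with $\Lambda_n\le a\le(1+1/n)\Lambda_n$. The first blocks are arbitrary blocks of one-letter words. Both $\log\Lambda_n$ and $\log\#B_n$ are asymptotic to $n^\gamma$. So the system is regular of dimension $1/2$, and $E(\cB)$ lies in the required set. Apply Proposition \ref{lower}.

Now let $\gamma<1/2$. Only the lower bound needs proof. Put $L_n=\sum_{j\le n}(j+1)$, so that $\varphi(L_n)\sim\varphi(L_{n-1})$. Put $d_n=\lceil\varphi(L_n)-\varphi(L_{n-1})\rceil$ in the case of $E_\gamma$, and $d_n=\lceil\alpha\varphi(L_n)\rceil$ in the case of $F(\gamma,\alpha)$. Then $\log d_n=o(n)$.

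Consider the words $v\in\{1,\dots,n^2\}^n$. For large $n$, their intervals have total length at least $1/2$, and $n\ll\log q(vd_n)\ll n\log n$. So there is a power $\Lambda_n$ of $2$ such that the $v$ with $\Lambda_n\le q(vd_n)<2\Lambda_n$ have total length $\gg1/(n\log n)$. Let $B_n$ be the set of the corresponding words $vd_n$. The first blocks are arbitrary, with words of length $n+1$.

Since $|I(v)|$ is comparable to $(d_n/\Lambda_n)^2$, we have $\log\#B_n=2\log\Lambda_n+o(n)$. So the system is regular of dimension $1$. For $x\in E(\cB)$, the partial quotients up to position $L_n$, other than the $d_j$, have sum $O(n^4)=o(\varphi(L_n))$. Hence $E(\cB)$ lies in the required set, and Proposition \ref{lower} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourier}]
For each of the sets we have just constructed a regular system whose measure $\nu$ is carried by the set, and whose dimension $s$ is the dimension of the set. The count in Step 3 of the proof of Proposition \ref{lower} gives $\nu(J)\le|J|^{s-o(1)}$ for short intervals $J$. So $\nu$ has dimension $s$. By \eqref{reggood} and Lemma \ref{decay}, $|\widehat\nu(\xi)|\le|\xi|^{-\eta}$ for large $|\xi|$.
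\end{proof}

\section{Generalizations}

Propositions \ref{lower} and \ref{upper} also apply to the level sets of Birkhoff averages. For a function $\psi:\N\to\R$ and $\alpha\in\R$, let
\[
L=L(\psi,\alpha)=\Big\{x:\ \lim_{n\to\infty}\frac1n\sum_{j=1}^n\psi(a_j(x))=\alpha\Big\}.
\]
The choice $\psi(a)=a$ gives the linear growth of $S_n$ studied in \cite{IJ}. The choice $\psi(a)=\log a$ gives the Khintchine spectrum of \cite{FLWW}.

\begin{thm}\label{birkhoff}
Suppose either that $\sigma=1/2$, or that $\sigma\in(0,1/2]$ and $\psi(a)\ge\log a$ for all $a$. If $\dim_HL>\sigma$, then for every missing-digit set $K$ with $\dim_HK>1-c(\sigma)$ and every $\omega\in\R$,
\[
\dim_H(L\cap(K+\omega))=\dim_HL+\dim_HK-1.
\]
\end{thm}

\begin{proof}
Let $\cW^\kappa$ be the set of words on which the mean of $\psi$ is within $\kappa$ of $\alpha$. Put
\[
s=\lim_{\kappa\to0}\ \limsup_{Q\to\infty}\frac{\log\#\{w\in\cW^\kappa:q(w)\le Q\}}{2\log Q}.
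\]
Let $x\in L$, and let $w=(a_{i+1},\dots,a_j)$ satisfy $q(w)\ge q_j^\theta$. The sum of $\psi$ over $w$ is $\alpha|w|+o(j)$. So $w\in\cW^\kappa$ for large $j$, provided that $|w|\gg j$.

This proviso holds whenever $w\notin\cW_\kappa$, because $\log q(w)\gg j$. If $\psi(a)\ge\log a$, it always holds, because then $\log q(w)\le(\alpha+\log2)|w|+o(j)$. Thus $L\subset X(\cW^\kappa\cup\cW_\kappa)$ in general, and $L\subset X(\cW^\kappa)$ when $\psi(a)\ge\log a$. By \eqref{sparse} and Proposition \ref{upper},
\[
\dim_H(L\cap(K+\omega))\le\max(s,\sigma)+\dim_HK-1.
\]
Taking $K=\R$ shows that $s\ge\dim_HL>\sigma$.

The words with $q\le Q$ fall into $O(\log^2Q)$ classes. By the definition of $s$, we can therefore find blocks $C_k\subset\cW^{1/k}$, each consisting of words of one length, whose sizes $Q_k$ tend to infinity and satisfy $\log\#C_k\sim2s\log Q_k$. Form a system by repeating $C_1$ many times, then $C_2$ many times, and so on. If the numbers of repetitions grow fast enough, the system is regular of dimension $s$, and $E(\cB)\subset L$. Proposition \ref{lower} gives $\dim_H(L\cap(K+\omega))\ge s+\dim_HK-1$. Taking $K=\R$ again shows that $s=\dim_HL$.
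\end{proof}

Finally, since $c(\sigma)$ does not depend on the base, the Cantor set can also be generalized.

\begin{thm}
Theorems \ref{good}, \ref{jump} and \ref{birkhoff} remain true, with the same constants, if $K$ is the set of numbers whose base-$b$ digits lie in a given transitive subshift of finite type.
\end{thm}

\begin{proof}
The admissible words of length $\ell$ define a missing-digit set in base $b^\ell$ which contains $K$. The loops of length $\ell$ at a fixed vertex of the graph of the subshift define one which is contained in $K$. As $\ell\to\infty$ through multiples of the period, the dimensions of both sets tend to $\dim_HK$. Apply the theorems to these two sets.
\end{proof}

For example, the results hold in base $2$ for the numbers whose expansion avoids a sufficiently long run of ones.

\end{document}
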